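\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\RCD}{\mathsf{RCD}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\HN}{\mathcal H^N}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\til}{\widetilde}
\newcommand{\ip}[1]{\langle #1\rangle}

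\title[Entropy, Ricci curvature and volume rigidity]{Volume entropy, Ricci curvature and sharp volume rigidity for $\RCD$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a closed orientable negatively curved locally symmetric manifold of sufficiently large dimension $N$, with Ricci curvature $-\kappa$. We prove that a non-collapsed $\RCD(-\kappa,N)$ space without boundary which maps to $Y$ with homological index $k$ has volume at least $k\Vol(Y)$, and that equality holds only for Riemannian coverings. For complex and quaternionic hyperbolic $Y$ this sharpens the entropy-volume inequality of Connell, Dai, N\'u\~nez-Zimbr\'on, Perales, Su\'arez-Serrato and Wei, whose consequence for the volume misses this bound by a definite factor. The proof couples two Bochner inequalities for the barycenter of a harmonic measure. As an application, the symmetric metric on $Y$ is the unique metric of least volume among those with $\Ric\ge-\kappa$.
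\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{volume entropy} of a metric measure space $(Z,d,\mathfrak m)$ is the growth rate
\[
h(Z)=\limsup_{R\to\infty}R^{-1}\log\mathfrak m(B(z,R)).
\]
Let $f:X\to Y$ be a continuous map to a closed orientable $N$-manifold. Write $\til Y$ for the universal cover of $Y$, and $\bar X$ for the cover of $X$ with fundamental group $\ker f_*$. Following \cite{C6}, set
\[
\ind_\pi(f)=[\pi_1(Y):f_*\pi_1(X)],\qquad \ind_H(f)=[H_N(Y):f_*H_N(X)],
\]
where an infinite index is replaced by $0$. If $X$ is a closed oriented $N$-manifold, then $\ind_H(f)=|\deg f|$.

Connell, Dai, N\'u\~nez-Zimbr\'on, Perales, Su\'arez-Serrato and Wei \cite[Theorem 1.1]{C6} carried the theorem of Besson--Courtois--Gallot \cite{BCG} over to singular spaces. If $(X,d,\HN)$ is a compact $\RCD(K,N)$ space without boundary, $N\ge3$, and $Y$ is negatively curved and locally symmetric, they show that
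\begin{equation}\label{old}
h(\bar X)^N\,\HN(X)\ \ge\ \ind_H(f)\,h(\til Y)^N\,\HN(Y).
\end{equation}
They also characterize equality when $\ind_H(f)=\ind_\pi(f)$.

The curvature bound $K$ does not appear in \eqref{old}. The usual way to bring it in is the estimate $h(\bar X)^2\le-K(N-1)$, see \cite{C6max}. This is sharp for real hyperbolic space, and for no other rank one symmetric space. To quantify the loss, let $m=0,1,3,7$ according as $Y$ is real, complex, quaternionic or Cayley hyperbolic. In the standard normalization (Section \ref{s:target}),
\begin{equation}\label{hk}
h:=h(\til Y)=N-1+m,\qquad \Ric_Y=-\kappa,\qquad \kappa=N-1+3m .
\end{equation}
For $K=-\kappa$, inequality \eqref{old} then gives
\begin{equation}\label{lossy}
\HN(X)\ \ge\ \Big(\frac{h^2}{\kappa(N-1)}\Big)^{N/2}\ind_H(f)\,\HN(Y).
\end{equation}
As $N\to\infty$, the constant tends to $e^{-1/2}$ in the complex case and to $e^{-3/2}$ in the quaternionic case. The second main theorem of \cite{C6}, on locally $\mathsf{CAT}(-1)$ targets, gives the smaller constant $((N-1)/\kappa)^{N/2}$. Our main result replaces these constants by the optimal one.

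\begin{Theorem}\label{main}
There is an absolute constant $N_0$ with the following property. Let $Y$ be a closed orientable negatively curved locally symmetric manifold of dimension $N\ge N_0$, with $\Ric_Y=-\kappa$. Let $(X,d,\HN)$ be a compact $\RCD(-\kappa,N)$ space without boundary. Then every continuous map $f:X\to Y$ satisfies
\begin{equation}\label{new}
\HN(X)\ \ge\ \ind_H(f)\,\HN(Y).
\end{equation}
Equality holds if and only if $X$ is a Riemannian manifold and $f$ is homotopic to a Riemannian covering.
\end{Theorem}

The equality case needs no relation between the two indices. In terms of entropy, Theorem \ref{main} strengthens \eqref{old} as follows.

\begin{Corollary}\label{entropy}
Let $Y$ be as in Theorem \ref{main}, let $K<0$, and let $h_K=h(\til Y)\sqrt{-K/\kappa}$ be the entropy of $\til Y$ rescaled to have Ricci curvature $K$. For every compact $\RCD(K,N)$ space $(X,d,\HN)$ without boundary and every continuous $f:X\to Y$,
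\[
\min\{h(\bar X),\,h_K\}^N\ \HN(X)\ \ge\ \ind_H(f)\,h(\til Y)^N\,\HN(Y).
\]
No smaller number can be put in place of $h_K$.
\end{Corollary}

We deduce Theorem \ref{main} from a Schwarz lemma in integral form.

\begin{Theorem}\label{schwarz}
Let $X$ and $Y$ be as in Theorem \ref{main}, and suppose that $\ind_\pi(f)\ne0$. Then $f$ is homotopic to a Lipschitz map $F$ with
\[
\int_X|\Jac F|\,d\HN\ \le\ \HN(X).
\]
If equality holds, then $F$ is a Riemannian covering.
\end{Theorem}

\begin{Remark}
For $m\ne0$ we believe these results to be new even when $X$ is $Y$ with another smooth metric; see Corollary \ref{riem}. The closest sharp statements we know require extra structure. Yau's Schwarz lemma \cite{Yau} concerns holomorphic maps. Munteanu's bound for the bottom of the spectrum \cite{Mun} and the refined entropy bounds of Ledrappier--Wang \cite{LW} assume that the domain is K\"ahler or quaternionic K\"ahler. LeBrun \cite{LeB} uses Seiberg--Witten theory to treat metrics on complex surfaces, under a scalar curvature bound.
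\end{Remark}

\begin{Remark}
We expect Theorem \ref{main} to hold in every dimension $N\ge3$, but we do not prove this. The case $m=0$ is covered in all these dimensions by \cite{C6}, up to the condition on the indices. Our argument leaves out finitely many symmetric spaces of rank one: the Cayley plane, and the complex and quaternionic hyperbolic spaces of dimension below $N_0$. The constant $N_0$ is effective but large, and we have not computed it.
\end{Remark}

\subsection{The barycenter technique and organization of the paper}

Besson, Courtois and Gallot \cite{BCG} bound the Jacobian of a barycenter map pointwise, using only the entropy. We keep their barycenter, but apply it to a harmonic measure in the sense of Garnett \cite{Gar}. The Laplacian of the resulting map $F$ can then be computed from first derivatives. By \eqref{lossy} we only have to gain a bounded factor in an $N$-th power. In high dimension this confines the problem to the set where $dF$ is at bounded Hilbert--Schmidt distance from an isometry. There we prove two estimates.
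\begin{enumerate}
\item A weighted form of the Eells--Sampson formula \cite{ES} bounds the failure of $F$ to be a local isometry by its tension field. The tension field is in turn bounded by the discrepancy between the harmonic measure and the visual measure of $\til Y$ at $F(x)$.
\item The Bochner formula for the Poisson kernel bounds this discrepancy by the failure of $F$ to be a local isometry. This use of the Bochner formula is modelled on \cite{LW,Mun}. The complex structures that are parallel in those papers are here pulled back by $F$.
\end{enumerate}
The constants in the two estimates have product $O(N^{-1/2})$. For large $N$ both defects must therefore vanish.

Section \ref{s:prelim} lists the facts we quote. Section \ref{s:natural} constructs $F$, states the two estimates as Propositions \ref{P1} and \ref{P2}, and derives the inequalities from them. Section \ref{s:rigid} treats equality, and Section \ref{s:app} gives applications. The two propositions are proved in Sections \ref{s:P1} and \ref{s:P2}.

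\section{Preliminaries}\label{s:prelim}

Throughout, $C$ and $c$ are positive \emph{absolute} constants, and $O(\cdot)$ has the same meaning. In particular they do not depend on $N$, which is assumed large. Thus $m\in\{0,1,3\}$. For tensors, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm. The traceless part of $B$ is $B^\circ$. Integrals over $X$ are taken against $\HN$.

\subsection{Calculus on $\RCD$ spaces}\label{s:calc}

The cover $\bar X$ is again a non-collapsed $\RCD(-\kappa,N)$ space \cite{MW}. Call a function \emph{regular} if it is locally Lipschitz and has locally bounded Laplacian. Call a vector field \emph{admissible} if it is a finite sum of terms $\varphi\nabla g$, with $g$ regular and $\varphi\in W^{1,2}\cap L^\infty$. We use the following results.

\smallskip
(A) \cite{Gig,Han,DPG}. Tangent spaces have dimension $N$ almost everywhere. A regular function $g$ has a Hessian in $L^2_{\rm loc}$, with $\tr\Hess g=\Delta g$, and the usual Leibniz and chain rules hold. If $\Delta g\in W^{1,2}_{\rm loc}$, then weakly
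\[
\tfrac12\Delta|\nabla g|^2\ge|\Hess g|^2+\ip{\nabla g,\nabla\Delta g}-\kappa|\nabla g|^2 .
\]

(B) \cite[Section 3.6]{Gig}. For admissible vector fields on $X$ put
\[
\cR(V,V')=\int_X\dv V\,\dv V'-\tr(\nabla V\circ\nabla V')+\kappa\ip{V,V'} .
\]
On a manifold this is $\int(\Ric+\kappa)(V,V')$. One has $\cR(V,V)\ge0$, and $\cR(\varphi V,V')=\cR(V,\varphi V')$ for $\varphi\in W^{1,2}\cap L^\infty$. These properties are stated in \cite{Gig} for test objects. They pass to admissible fields by heat flow approximation, because all factors are bounded.

(C) A positive harmonic function $u$ on $\bar X$ satisfies $|\nabla\log u|^2\le\kappa(N-1)$ \cite{ZZ}. For bounded $g$, the Bakry--\'Emery estimate for the heat semigroup $\mathsf h_t$ \cite{AGS} gives the reverse Poincar\'e inequality
\[
(1-e^{-2\kappa t})\,|\nabla\mathsf h_tg|^2\le\kappa\,\big(\mathsf h_t(g^2)-(\mathsf h_tg)^2\big).
\]

(D) A function with $|\nabla g|\le1$ almost everywhere has a $1$-Lipschitz representative \cite{AGS}. The volume of a ball is at most that of a ball of the same radius in the simply connected space form with $\Ric=-\kappa$ \cite{DPG}. For each $\eta>0$, the heat kernel of $X$ at times $t\le1$ is at most a constant, depending on $X$ and $\eta$, times $t^{-N/2}e^{-d(x,z)^2/((4+\eta)t)}$ \cite{JLZ}.

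(E) \cite[Sections 2 and 3]{C6}. For a Lipschitz map $F:X\to Y$ the area formula holds, and
\[
\int_X|\Jac F|=\int_Y\#F^{-1}(y)\,d\HN(y)\ \ge\ \ind_H(F)\,\HN(Y).
\]
Moreover, $\ind_H(F)\neq0$ implies $\ind_\pi(F)\ne0$.

\subsection{The target}\label{s:target}

Scale $Y$ so that its maximal sectional curvature is $-1$; then \eqref{hk} holds. Let $J_1,\dots,J_m$ be a local orthonormal frame of the parallel bundle of complex structures. The operators
\[
\cP(B)=\sum_\alpha J_\alpha BJ_\alpha^{T},\qquad \cL(B)=\cP(B)-B
\]
on symmetric endomorphisms are globally defined and parallel, and $|\cL(B)|\le4|B|$. The curvature tensor is given by
\begin{equation}\label{jacobi}
-R^Y(\cdot,\xi)\xi=|\xi|^2I-\xi\otimes\xi+3\cP(\xi\otimes\xi).
\end{equation}
Let $B_\theta$ be the Busemann function of $\theta\in\partial\til Y$, and let $v=\nabla B_\theta$. Its Hessian is
\[
Q_v=I+\cL(v\otimes v).
\]
Hence $Q_vv=0$, $Q_vJ_\alpha v=2J_\alpha v$ and $\tr Q_v=h$. Differentiating, and using $\dv\Hess B_\theta=\nabla\Delta B_\theta+\Ric_Y(v)$, we get
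\begin{equation}\label{dQ}
\nabla_\xi Q_v=\cL(Q_v\xi\otimes v+v\otimes Q_v\xi),\qquad \dv Q_v=-\kappa v .
\end{equation}

\section{Properties of the harmonic measure and the natural map}\label{s:natural}

From now on $\ind_\pi(f)\neq0$. The deck group $\Gamma$ of $\bar X$ is then a cocompact lattice acting on $\til Y$, so it has no finite orbit in $\partial\til Y$.

\subsection{Harmonic measures}

\begin{Lemma}\label{harm}
There is a $\Gamma$-equivariant family $\mu_x=u(x,\cdot)\,\mu_o$, $x\in\bar X$, of non-atomic probability measures on $\partial\til Y$ such that each $u(\cdot,\theta)$ is a positive harmonic function. Put $a=-\nabla_x\log u$, and write $\E$ for integration against $\mu_x$. Then almost everywhere
\begin{equation}\label{abounds}
\E a=0,\qquad |a|^2\le\kappa(N-1),\qquad \E[a\otimes a]\le\kappa I .
\end{equation}
\end{Lemma}

\begin{proof}
The equivariant measurable maps from $\bar X$ to the probability measures on $\partial\til Y$ form a non-empty weak-$*$ compact convex set. The heat semigroup acts on it by commuting continuous affine maps. By the Markov--Kakutani theorem there is a fixed point $\mu$. For every Borel set $S$, the function $x\mapsto\mu_x(S)$ is then harmonic.

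Fix $o\in\bar X$ and a generating sequence of finer and finer finite partitions of $\partial\til Y$. Let $S_j(\theta)$ be the cell containing $\theta$ in the $j$-th partition. By (C), the functions $\mu_x(S_j(\theta))/\mu_o(S_j(\theta))$ have uniformly Lipschitz logarithms. By martingale convergence they tend to $d\mu_x/d\mu_o$ on a countable dense set of points $x$, for $\mu_o$-almost every $\theta$. The convergence is therefore locally uniform, and the limit $u(\cdot,\theta)$ is positive and harmonic.

The function $\sum_\theta\mu_x(\{\theta\})^2$ is $\Gamma$-invariant, with Laplacian $2\sum_\theta|\nabla\mu_x(\{\theta\})|^2$. Integrating over $X$ shows that the mass of each atom is independent of $x$. The atoms of largest mass would form a finite $\Gamma$-invariant set, so there are no atoms.

The first two assertions in \eqref{abounds} follow from $\mu_x(\partial\til Y)=1$ and from (C). For the third, let $g$ be continuous on $\partial\til Y$. The function $\E g$ is harmonic with gradient $-\E[ga]$, and $\mathsf h_t((\E g)^2)\le\E g^2$. Letting $t\to\infty$ in (C) gives $|\E[ga]|^2\le\kappa\,\E g^2$. Applying this to a countable dense set of functions $g$ gives the claim.
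\end{proof}

\subsection{The natural map}

Let $F(x)\in\til Y$ be the barycenter of $\mu_x$ \cite{BCG}. It is the unique point at which
\begin{equation}\label{bary}
\E v=0,\qquad\text{where } v=\nabla B_\theta(F(x)).
\end{equation}
The map $F$ is equivariant. It descends to a map $X\to Y$, also denoted $F$, which is homotopic to $f$ along geodesics. Put
\[
H=\E[v\otimes v],\qquad Q=\E Q_v=I+\cL(H),\qquad \sigma=\E[v\otimes v\otimes v].
\]
Then $\tr H=1$, $\tr Q=h$, $I-H\le Q\le2I$ and $|\sigma|\le1$. Since $\mu_x$ has no atoms, $Q$ is positive definite. By the implicit function theorem, $F$ is locally a smooth function of the Lipschitz harmonic map $x\mapsto u(x,\cdot)\in L^2(\mu_o)$. Thus $\varphi\circ F$ is regular for every smooth $\varphi$.

We write
\[
A=dF,\qquad A_i=Ae_i,\qquad P=AA^T,\qquad \tau=\sum_i\nabla_{e_i}A_i,\qquad \mathsf J=|\Jac F|,
\]
where $(e_i)$ is an orthonormal frame and $\tau$ is the tension field. Differentiating \eqref{bary} once, and then taking its Laplacian, gives
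\begin{align}
QA&=\E[v\otimes a],\label{first}\\
Q\tau&=2\,\E[Q_vAa]-\sum_i\E[(\nabla_{A_i}Q_v)A_i].\label{second}
\end{align}
From \eqref{first} and \eqref{abounds} we obtain
\begin{equation}\label{QPQ}
\E\ip{v,Aa}=\tr(QP),\qquad QPQ\le\kappa H .
\end{equation}
From \eqref{dQ} and \eqref{bary} we obtain
\begin{equation}\label{EdQ}
|\E\,\nabla Q_v|\le C|\sigma|,\qquad \E\dv Q_v=0 .
\end{equation}

We measure the distance from $A$ to the isometries by
\[
t=\tr(P-I),\qquad \delta=|P-I| .
\]

\begin{Lemma}\label{jac}
There is an absolute constant $C_0$ such that $\delta\le C_0$ almost everywhere on $\{\mathsf J\ge1/2\}$.
\end{Lemma}

\begin{proof}
Put $P'=QPQ$. Then $\mathsf J^2=\det P'/(\det Q)^2$ and $P'\le\kappa H$.

Suppose first that $\|H\|=1-\beta>1/2$. Then $\det H\le(\beta/(N-1))^{N-1}$, and $\det Q\ge\det(I-H)\ge\beta/2$. Hence $\mathsf J^2\le CN2^{-N}<1/4$.

So $\|H\|\le1/2$ wherever $\mathsf J\ge1/2$. There $Q\ge I/2$ and $\det Q\ge e^{-2}$, so $\det P'\ge c$. Also $\tr P'\le\kappa\le N+8$. The eigenvalues $p_j$ of $P'$ therefore satisfy $\sum_j(p_j-1-\log p_j)\le C$, which gives $|P'-I|\le C$. Since $|Q-I|\le4$, it follows that $|P-I|\le C$.
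\end{proof}

Fix the absolute constant $\eps=\min\{10^{-4},\,1/(2+2C_0)\}$, and define
\[
s=t-\eps\delta^2,\qquad \Omega=\{s>-1\},\qquad D=\min\{1,\,s^2+\delta^2\}.
\]
We have $\log(1+x)\le x-x^2/(2+2C_0)$ for $-1<x\le C_0$. Together with Lemma \ref{jac}, this gives
\begin{equation}\label{Js}
\mathsf J\le\max\{1/2,\ e^{s/2}\}\qquad\text{almost everywhere on }X.
\end{equation}
We measure the discrepancy between $\mu_x$ and the visual measure by
\[
\zeta=\E|a-hA^Tv|^2,\qquad \hat\zeta=\zeta+ND,\qquad \rho=\frac{\E|a|^2-h^2}{N}.
\]

\begin{Lemma}\label{apriori}
Almost everywhere on $\Omega$ the following hold.
\begin{enumerate}
\item[(a)] $|t|+\delta\le C$, \ $t^2+\delta^2\le CD$, \ $\eps\|P\|\le1/12$, \ and $\|H\|+|H^\circ|\le C/N$.
\item[(b)] $\zeta\le CN$ and $|\rho|\le C$.
\item[(c)] $\E|Aa-hv|^2\le C\hat\zeta$, \ $\E(|a|^2-h^2)^2\le CN^2\hat\zeta$, \ and $|\tau|^2\le C\hat\zeta/N$.
\item[(d)] If moreover $\delta\le1/2$, then $|H^\circ|\le CN^{-3/2}\sqrt\zeta$ and
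\[
\zeta\le2N\rho-\frac{2h^2}{N}\,t+CN\delta^2 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Since $Q^2\ge2Q-I\ge I-2H$, relation \eqref{QPQ} gives
\begin{equation}\label{trace}
0\le\tr(\kappa H-QPQ)\le 8-t+2\tr(HP).
\end{equation}
As $\tr(HP)\le1+\delta$, on $\Omega$ we get $\eps\delta^2-1<t\le10+2\delta$. So $t$ and $\delta$ are bounded, and $t^2+\delta^2\le CD$.

By \eqref{trace}, $\kappa H$ is the sum of $QPQ$ and a non-negative matrix of bounded trace. Also $|QPQ-I|\le C$, because $|Q-I|\le4$. Hence $|\kappa H-I|\le C$, which gives the bounds on $H$.

It follows that $\tr(HP)\le1+|H|\delta\le3/2$ for large $N$. Then \eqref{trace} improves to $t\le11$. Thus $\eps\delta^2\le12$, and $\eps\|P\|\le\eps+\sqrt{12\eps}\le1/12$.

(b) By \eqref{QPQ}, $\zeta=\E|a|^2-2h\tr(QP)+h^2\tr(HP)$. Split $H$ and $Q$ into their trace and traceless parts, and use $Q^\circ=\cL(H^\circ)$. This gives
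\begin{equation}\label{zeta}
\zeta=N\rho-\frac{h^2}{N}\,t+O(N^2|H^\circ|\,\delta).
\end{equation}
By \eqref{abounds} we have $\rho\le C$. Now (b) follows from (a) and $\zeta\ge0$.

(c) We have
\[
Aa-hv=A(a-hA^Tv)+h(P-I)v,\qquad \big||a|-h\big|\le|a-hA^Tv|+h|(P-I)v|.
\]
Moreover $h^2\,\E|(P-I)v|^2\le h^2\|H\|\delta^2\le CN\delta^2$, and $|a|\le CN$. The first two bounds follow.

Put $w=Aa-hv$. Since $Q_vv=0$ and $\E w=0$,
\[
\E[Q_vAa]=\E[(Q_v-I)w]=-\E[\ip{v,w}v]+\sum_\alpha J_\alpha\E[\ip{J_\alpha v,w}v].
\]
The squared norm of this vector is at most $C\|H\|\,\E|w|^2\le C\hat\zeta/N$. The last term of \eqref{second} is a contraction of $\E\nabla Q_v$ with $P$. By \eqref{EdQ} we may replace $P$ by $P-I$ in it, and its norm is at most $C\delta$. Since $Q\ge I/2$, the bound on $\tau$ follows.

(d) By \eqref{first}, $(Q-hH)A=\E[v\otimes(a-hA^Tv)]$. The squared norm of the right side is at most $\|H\|\zeta$. Here $\|A^{-1}\|\le2$, and $Q-hH=\cL(H^\circ)-hH^\circ$ has norm at least $(h-4)|H^\circ|$. This bounds $H^\circ$. The error term in \eqref{zeta} is then at most $C\delta\sqrt{N\zeta}\le\zeta/2+CN\delta^2$.
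\end{proof}

\subsection{Proof of the inequalities in Theorems \ref{main} and \ref{schwarz}}\label{s:ineq}

Let $\chi_0:[0,\infty)\to[0,1]$ be a fixed smooth function, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. Put
\[
\chi=\chi_0(s^2+\delta^2),\qquad W=e^s(1+s)_+^2,\qquad W'=\frac{dW}{ds}.
\]
Then $0\le W\le W'\le C$, and both functions vanish off $\Omega$. On $\{\chi>0\}$ we have $\delta\le1/2$ and $W\ge c$. On $\{\chi<1\}$ we have $D\ge1/8$. The three defects are
\[
\cD=\int_X(\mathsf J-1)+\int_XD,\qquad \cG=\int_XW|\nabla A|^2+W'|\nabla s|^2,\qquad \cZ=\int_X\chi^2\zeta .
\]
They are finite, and they are non-negative under the assumption
\begin{equation}\label{ass}
\int_X\mathsf J\ \ge\ \HN(X).
\end{equation}

\begin{Proposition}\label{P1}
If \eqref{ass} holds, then $N\cD+\cG\le C\cZ/N$.
\end{Proposition}

\begin{Proposition}\label{P2}
If \eqref{ass} holds, then $\cZ\le C\sqrt N\,(N\cD+\cG)$.
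\end{Proposition}

The proofs are postponed to Sections \ref{s:P1} and \ref{s:P2}. Together the propositions give $N\cD+\cG\le CN^{-1/2}(N\cD+\cG)$. Hence, for $N\ge N_0$,
\begin{equation}\label{vanish}
\eqref{ass}\quad\Longrightarrow\quad \cD=\cG=0\quad\Longrightarrow\quad P=I\ \text{ and }\ \nabla A=0\ \text{ almost everywhere.}
\end{equation}
In particular, \eqref{ass} can hold only as an equality. This is the inequality in Theorem \ref{schwarz}. Inequality \eqref{new} is trivial if $\ind_H(f)=0$, and otherwise it follows from (E).

\section{Rigidity cases}\label{s:rigid}

\begin{proof}[Proof of the equality cases in Theorems \ref{main} and \ref{schwarz}]
If equality holds in \eqref{new}, then $\ind_H(f)\ne0$, and \eqref{ass} holds by (E). So in both theorems we may apply \eqref{vanish}. By (D), $F:X\to Y$ is $1$-Lipschitz. Also $\Delta(\varphi\circ F)=(\Delta\varphi)\circ F$ for every smooth $\varphi$, so $F$ intertwines the heat semigroups of $X$ and $Y$.

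Fix $x\in X$ and $y\in Y$. Apply the intertwining relation at $x$ to the indicator function of a small ball $B$ about $y$. Compare the Gaussian bound in (D) with Varadhan's formula on $Y$, as time tends to $0$. This gives $d(x,F^{-1}(B))\le d(F(x),y)$. Shrinking $B$, we conclude:
\begin{equation}\label{lift}
\text{there is }z\in F^{-1}(y)\text{ with }d(x,z)\le d(F(x),y).
\end{equation}
Thus $F$ maps each ball onto the ball of the same radius about the image of its center.

Suppose that $F(x)=F(x')=y$ and $d(x,x')=r>0$. The ball $B(x,2r)$ covers $B(y,2r)$. It contains the disjoint balls $B(x,r/2)$ and $B(x',r/2)$, each of which covers $B(y,r/2)$. Since $\mathsf J=1$, the area formula gives
\[
\HN(B(x,2r))\ge\HN(B(y,2r))+\HN(B(y,r/2)).
\]
For $r$ below some $r_0>0$ this contradicts the volume bound in (D). So distinct points of a fiber are at distance at least $r_0$.

Now let $d(x,x')<r_0/2$, and apply \eqref{lift} with $y=F(x')$. The resulting point $z$ satisfies $d(z,x')<r_0$, so $z=x'$. Hence $d(x,x')=d(F(x),F(x'))$. Therefore $F$ maps small balls isometrically onto balls. As $X$ is compact, $F$ is a Riemannian covering.

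Conversely, a Riemannian covering of degree $k$ has $\ind_H=k$ and gives equality in \eqref{new}.
\end{proof}

\section{Applications}\label{s:app}

\begin{proof}[Proof of Corollary \ref{entropy}]
Multiply the distance of $X$ by $\lambda=\sqrt{-K/\kappa}$. The result is an $\RCD(-\kappa,N)$ space of volume $\lambda^N\HN(X)$. Theorem \ref{main} gives the inequality with $h_K=\lambda h$, and \eqref{old} gives it with $h(\bar X)$. The manifold $Y$, rescaled to have Ricci curvature $K$, shows that $h_K$ is optimal.
\end{proof}

\begin{Corollary}\label{riem}
Let $(Y,g_0)$ be a closed complex or quaternionic hyperbolic manifold of real dimension $N\ge N_0$, with $\Ric_{g_0}=-\kappa g_0$. Every Riemannian metric $g$ on $Y$ with $\Ric_g\ge-\kappa g$ satisfies $\Vol(Y,g)\ge\Vol(Y,g_0)$, with equality only if $g$ is isometric to $g_0$. In particular, up to isometry and scaling, $g_0$ is the only minimizer of $|\mathrm{scal}_g|^{N/2}\Vol(Y,g)$ among Einstein metrics on $Y$.
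\end{Corollary}

\begin{proof}
Such a manifold is orientable. Apply Theorem \ref{main} to the identity map $(Y,g)\to(Y,g_0)$. Since $\pi_1(Y)$ has exponential growth, an Einstein metric on $Y$ has negative Einstein constant. It can therefore be scaled so that $\Ric_g=-\kappa g$.
\end{proof}

\section{Proof of Proposition \ref{P1}}\label{s:P1}

\emph{Step 1: a weighted Bochner inequality.} Put
\[
\psi=I-2\eps(P-I),\qquad S=\psi A,\qquad V=WS .
\]
Then $\nabla s=2\ip{S,\nabla A}$. By Lemma \ref{apriori}(a), $\psi\ge\frac56I$ on $\Omega$.

Embed $Y$ isometrically in some $\mathbf R^L$, and regard $A$ and $V$ as $L$-tuples $(A^l)$ and $(V^l)$ of admissible vector fields. We can write $V=\Xi^2A$, where $\Xi=(W\psi)^{1/2}$ is a symmetric matrix with entries in $W^{1,2}\cap L^\infty$. By (B),
\[
\sum_l\cR(V^l,A^l)=\sum_l\cR\big((\Xi A)^l,(\Xi A)^l\big)\ge0 .
\]
Split the derivatives on the left into their components tangent and normal to $Y$. By the Gauss equation and \eqref{jacobi}, the normal components contribute $-\int W\mathcal C$, where
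\[
\mathcal C=-\sum_{i,j}\ip{R^Y(A_j,A_i)A_i,S_j}=\big\langle(\tr P)I-P+3\cP(P),\ \psi P\big\rangle .
\]
For the tangential components we use the symmetry of $\nabla A$. The result is
\begin{multline}\label{ES}
\int_XW\ip{\nabla S,\nabla A}+\tfrac12W'|\nabla s|^2+W\big(\mathcal C-\kappa\tr(\psi P)\big)\\
\le\int_XW\ip{\dv S,\tau}+W'\ip{S\nabla s,\tau}.
\end{multline}

\emph{Step 2: the terms of \eqref{ES} on $\Omega$.} Since $\nabla S=\psi\nabla A-2\eps(\nabla P)A$,
\[
\ip{\nabla S,\nabla A}\ge(1-6\eps\|P\|)|\nabla A|^2\ge\tfrac12|\nabla A|^2 .
\]
Next, $|\psi P-I|\le C\delta$ and $\tr(\psi P)=N+O(|t|+\delta^2)$. As $\kappa=N-1+3m$, we get
\[
\mathcal C-\kappa\tr(\psi P)=\big\langle tI-(P-I)+3\cP(P-I),\ \psi P\big\rangle=\kappa t+O(D).
\]
Finally, $\dv S=\psi\tau-2\eps\sum_i(\nabla_{e_i}P)A_i$, and
\[
\sum_i(\nabla_{e_i}P)A_i=\sum_{i,j}\ip{A_i,A_j}\,\nabla A(e_i,e_j)+\tfrac12A\nabla t .
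\]
Since $|A^TA-I|=\delta$, the double sum equals $\tau+O(\delta|\nabla A|)$. Also $\nabla t=\nabla s+O(\delta|\nabla A|)$. Therefore
\[
|\dv S|\le C(|\tau|+|\nabla s|+|\nabla A|),
\]
with a constant that does not depend on $N$.

Insert these estimates in \eqref{ES}, and use $W\le W'\le C$ and the Cauchy--Schwarz inequality. We find
\begin{equation}\label{ES2}
\tfrac14\cG+\kappa\int_XWt\ \le\ C\int_\Omega(|\tau|^2+D)\ \le\ \frac CN\,\cZ+C\int_XD .
\end{equation}
The last inequality uses Lemma \ref{apriori}(c), together with $\zeta\le CN\le CND$ on $\Omega\cap\{\chi<1\}$.

\emph{Step 3: comparison with the Jacobian.} For every real $s$,
\[
\max\{-\tfrac12,\ e^{s/2}-1\}+c\min\{1,s^2\}\le\tfrac12se^s\le\tfrac12sW .
\]
Moreover $D\le C(\min\{1,s^2\}+W\delta^2)$, because $W\ge c$ when $|s|\le1/2$. Since $t=s+\eps\delta^2$, inequality \eqref{Js} now gives
\[
\mathsf J-1+cD\le\tfrac12Wt\qquad\text{almost everywhere on }X .
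\]
Under \eqref{ass} this implies $\int D\le\cD\le C\int Wt$. So \eqref{ES2} yields $cN\cD+\frac14\cG\le C\cZ/N+C\cD$. For large $N$ the last term is absorbed by the left side. \qed

\section{Proof of Proposition \ref{P2}}\label{s:P2}

All pointwise estimates in this section are made on $\{\chi>0\}$. There the whole of Lemma \ref{apriori} applies, and $\|A\|+\|A^{-1}\|\le C$. The bounds $W'\ge W\ge c$ and $|\nabla\chi|\le C(|\nabla s|+|\nabla A|)$ give
\begin{equation}\label{cut}
\int_X|\nabla\chi|^2+\chi^2|\nabla A|^2\le C\cG .
\end{equation}
On this set $\mathsf J-1=t/2+O(D)$. On $\{\chi<1\}$ we have $|\mathsf J-1|\le C\le CD$, by \eqref{Js} and Lemma \ref{apriori}(a). Under \eqref{ass} it follows that
\begin{equation}\label{meant}
\Big|\int_X\chi^2t\Big|\le C\cD .
\end{equation}

\emph{Step 1: the Bochner formula for the Poisson kernel.} The function $-\log u$ has gradient $a$ and Laplacian $|a|^2$. By (A),
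\[
\tfrac12\Delta(u|a|^2)\ge u\,(|\nabla a|^2-\kappa|a|^2).
\]
By (A) and (C), the local $L^2$ norms of $\nabla a$ are bounded uniformly in $\theta$. We may therefore integrate against $\mu_o$. The result is $\Gamma$-invariant and descends to $X$. We test it against
\[
\omega=\chi^2e^\rho\in W^{1,2}\cap L^\infty ,
\]
which is comparable to $\chi^2$ by Lemma \ref{apriori}(b). This gives
\begin{equation}\label{Boch}
\begin{split}
\int_X\omega\,\E\big[|\nabla a|^2-\kappa|a|^2\big]&\le-\frac N2\int_X\ip{\nabla\omega,\nabla\rho}\\
&\le-\frac N4\int_X\omega|\nabla\rho|^2+CN\int_X|\nabla\chi|^2 .
\end{split}
\end{equation}

Put $\xi_\alpha=J_\alpha v$, and define
\[
T=\sum_\alpha A^T\xi_\alpha\otimes A^T\xi_\alpha,\qquad M=\frac1h\big(|a|^2I-a\otimes a\big)+hT,\qquad U=\nabla a-M .
\]
In the model case $X=Y$, the tensor $M$ is exactly $\nabla a$. We expand $|\nabla a|^2=|U|^2+2\ip{\nabla a,M}-|M|^2$ and use $\tr\nabla a=|a|^2$:
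\begin{equation}\label{expand}
\begin{split}
|\nabla a|^2={}&|U|^2+\frac{2h-N+1}{h^2}|a|^4-\frac2h\nabla a(a,a)+2h\ip{\nabla a,T}\\
&-2|a|^2\tr T+2T(a,a)-h^2|T|^2 .
\end{split}
\end{equation}
Since $\nabla u=-ua$ and $\Delta u=0$,
\[
\dv(u|a|^2a)=2u\,\nabla a(a,a),\qquad \dv(uTa)=u\big(\ip{\nabla a,T}-T(a,a)+\ip{\dv T,a}\big).
\]
We use these identities to integrate by parts the two terms of \eqref{expand} that are linear in $\nabla a$. This produces the additional term
\[
\int_X\Big\langle\nabla\omega,\ \frac1h\E[|a|^2a]-2h\,\E[Ta]\Big\rangle .
\]

By \eqref{abounds} and Lemma \ref{apriori}(c),
\[
|\E[|a|^2a]|=|\E[(|a|^2-h^2)a]|\le CN^{3/2}\hat\zeta^{1/2}.
\]
Write again $w=Aa-hv$. Then $\ip{\xi_\alpha,Aa}=\ip{\xi_\alpha,w}$, and so
\[
|\E[Ta]|\le C(\|H\|\,\E|w|^2)^{1/2}\le C(\hat\zeta/N)^{1/2}.
\]
The additional term is thus bounded in absolute value by
\[
C\int_X|\nabla\omega|(N\hat\zeta)^{1/2}\le\frac N4\int_X\omega|\nabla\rho|^2+CN\int_X|\nabla\chi|^2+C\int_X\chi^2\hat\zeta .
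\]
The terms $T(a,a)$ are non-negative and have positive coefficients, so we drop them. From \eqref{Boch} and \eqref{cut} we conclude that
\begin{multline}\label{Boch2}
\int_X\omega\,\E\Big[|U|^2+\frac{2h-N+1}{h^2}|a|^4-\kappa|a|^2-2|a|^2\tr T-h^2|T|^2-2h\ip{\dv T,a}\Big]\\
\le CN\cG+C\int_X\chi^2\hat\zeta .
\end{multline}

\emph{Step 2: third moments.} We claim that
\begin{equation}\label{third}
N\,\big|\E[v\otimes v\otimes a]\big|\le C\big(|\nabla A|+(\E|U|^2)^{1/2}+N\hat\zeta^{1/2}\big).
\end{equation}
Differentiating \eqref{first} in a direction $e$ gives
\[
\E[\ip{a,e}\,v\otimes a]=\E[v\otimes\nabla_ea]+\E[Q_vAe\otimes a]+\E[\ip{a,e}Q_v]A-\E[\nabla_{Ae}Q_v]A-Q\nabla_eA .
\]
We regard each term as a $3$-tensor. Replacing $a$ by $hA^Tv$ shows that
\begin{equation}\label{replace}
\big|\E[v\otimes v\otimes a]\big|\le CN|\sigma|+\zeta^{1/2},\qquad \big|\E[v\otimes a\otimes a]\big|\ge cN^2|\sigma|-CN\zeta^{1/2}.
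\end{equation}
Since $\E a=0$, the second and third terms on the right have norm at most $C|\E[v\otimes v\otimes a]|$. The fourth has norm at most $C|\sigma|$, by \eqref{EdQ}. The fifth has norm at most $2|\nabla A|$.

In the first term we write $\nabla a=U+M$. We have $|\E[v\otimes U]|\le(\E|U|^2)^{1/2}$. Since $\E v=0$,
\[
\E[v\otimes M]=\frac1h\E[(|a|^2-h^2)v]\otimes I-\frac1h\E[v\otimes a\otimes a]+h\,\E[v\otimes T].
\]
The first summand has norm at most $C(N\hat\zeta)^{1/2}$. The second is absorbed by the left side. The third has norm at most $CN|\sigma|$. Altogether,
\[
N^2|\sigma|\le C\big(|\nabla A|+(\E|U|^2)^{1/2}+N\hat\zeta^{1/2}+N|\sigma|\big).
\]
For large $N$ the last term is absorbed, and \eqref{third} follows from \eqref{replace}.

\emph{Step 3: the terms containing $T$.} Put
\[
\mathsf e=N^{1/2}\hat\zeta+N^{3/2}\big(|\nabla A|^2+ND\big).
\]
Note that
\begin{equation}\label{amgm}
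N\hat\zeta^{1/2}\big(|\nabla A|+(ND)^{1/2}\big)\le C\mathsf e .
\end{equation}
We write $g\approx g'$ if $g-g'=\lambda t+O(\mathsf e)$, where $\lambda$ is a constant that depends only on $N$ and $m$ and satisfies $|\lambda|\le CN$. Put
\[
q=\sum_\alpha\ip{(P-I)\xi_\alpha,\xi_\alpha},\qquad\text{so that}\quad \E q=\ip{P-I,\cP(H)},\quad |q|\le C\delta .
\]
Splitting $H$ and $Q$ into trace and traceless parts and using Lemma \ref{apriori}(d), we get
\begin{equation}\label{linear}
h^2\,\E q\approx0,\qquad h\,\E\ip{v,Aa}=h\tr(QP)\approx h^2 .
\end{equation}
We have $\tr T=m+q$ and $|T|^2=m+2q+O(\delta^2)$. By Lemma \ref{apriori}(c), $|\E[(|a|^2-h^2)q]|\le CN\hat\zeta^{1/2}\delta$. Hence
\begin{equation}\label{Tterms}
\E[|a|^2\tr T]\approx m\,\E|a|^2,\qquad h^2\,\E|T|^2\approx mh^2 .
\end{equation}

To compute $\dv T$, choose the frame $J_\alpha$ to be parallel at the point under consideration. Then $\nabla_e\xi_\alpha=J_\alpha Q_vAe$, and
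\begin{equation}\label{divT}
\begin{split}
\ip{\dv T,a}={}&\sum_\alpha\big(\ip{\tau,\xi_\alpha}+\tr(J_\alpha Q_vP)\big)\ip{\xi_\alpha,w}+\sum_\alpha\ip{J_\alpha Q_vP\xi_\alpha,Aa}\\
&+\sum_\alpha\ip{\nabla A(A^T\xi_\alpha,a),\xi_\alpha}.
\end{split}
\end{equation}
We treat the three sums in turn.

Since $J_\alpha$ is skew, $\tr(J_\alpha Q_vP)=\tr\big(J_\alpha(Q_v-I)(P-I)\big)=O(\delta)$. By Lemma \ref{apriori}(c), $h$ times the expectation of the first sum is $O(N^{1/2}\hat\zeta+N\delta\hat\zeta^{1/2})=O(\mathsf e)$.

We have $J_\alpha Q_v\xi_\alpha=-2v$ and $Aa=hv+w$. So the second sum equals
\[
-2m\ip{v,Aa}-2hq+O(\delta|w|).
\]
By \eqref{linear}, $h$ times its expectation is $\approx-2mh^2$.

The expectation of the third sum is at most $C|\nabla A|\,|\E[v\otimes v\otimes a]|$ in absolute value. By \eqref{third} and \eqref{amgm}, $2h$ times this quantity is at most $\E|U|^2+C\mathsf e$.

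\emph{Step 4: conclusion.} By \eqref{Tterms} and \eqref{divT}, the expectation in \eqref{Boch2} is at least $\E\,p(|a|^2)+\lambda t-C\mathsf e$. Here $\lambda$ is a constant with $|\lambda|\le CN$, and
\[
p(x)=\frac{N-1+2m}{h^2}\,x^2-(N-1+5m)\,x+3mh^2 .
\]
The polynomial $p$ is convex, with $p(h^2)=0$ and $p'(h^2)=N-1-m$. Therefore
\[
\E\,p(|a|^2)\ge(N-1-m)N\rho .
\]

Next, $|\omega-\chi^2|\le C\chi^2|\rho|\le C\chi^2\hat\zeta^{1/2}$, by Lemma \ref{apriori}(b) and (c). So \eqref{meant} and \eqref{amgm} give
\[
\Big|\lambda\int_X\omega t\Big|\le CN\cD+C\int_X\chi^2\mathsf e .
\]
By \eqref{cut}, $\int\chi^2\mathsf e\le N^{1/2}\cZ+CN^{3/2}(N\cD+\cG)$. Finally $\omega\rho\ge\chi^2\rho$, because $\rho e^\rho\ge\rho$. Dividing \eqref{Boch2} by $N-1-m$, we arrive at
\[
N\int_X\chi^2\rho\le CN^{-1/2}\cZ+CN^{1/2}(N\cD+\cG).
\]
Now multiply the inequality in Lemma \ref{apriori}(d) by $\chi^2$, integrate, and use \eqref{meant}:
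\[
\cZ\le2N\int_X\chi^2\rho+CN\cD\le CN^{-1/2}\cZ+CN^{1/2}(N\cD+\cG).
\]
For large $N$ the first term on the right is absorbed, and the proposition follows. \qed

\begin{thebibliography}{99}

\bibitem{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014), 1405--1490.

\bibitem{BCG} G.~Besson, G.~Courtois, S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{C6max} C.~Connell, X.~Dai, J.~N\'u\~nez-Zimbr\'on, R.~Perales, P.~Su\'arez-Serrato, G.~Wei, \emph{Maximal volume entropy rigidity for $\RCD^*(-(N-1),N)$ spaces}, J. London Math. Soc. 104 (2021), 1615--1681.

\bibitem{C6} C.~Connell, X.~Dai, J.~N\'u\~nez-Zimbr\'on, R.~Perales, P.~Su\'arez-Serrato, G.~Wei, \emph{Volume entropy and rigidity for $\RCD$-spaces}, arXiv:2411.04327.

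\bibitem{DPG} G.~De Philippis, N.~Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018), 613--650.

\bibitem{ES} J.~Eells, J.~H.~Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem{Gar} L.~Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983), 285--311.

\bibitem{Gig} N.~Gigli, \emph{Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018), no. 1196.

\bibitem{Han} B.-X.~Han, \emph{Ricci tensor on $\RCD^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018), 1295--1314.

\bibitem{JLZ} R.~Jiang, H.~Li, H.~Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016), 601--627.

\bibitem{LeB} C.~LeBrun, \emph{Kodaira dimension and the Yamabe problem}, Comm. Anal. Geom. 7 (1999), 133--156.

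\bibitem{LW} F.~Ledrappier, X.~Wang, \emph{An integral formula for the volume entropy with applications to rigidity}, J. Differential Geom. 85 (2010), 461--477.

\bibitem{MW} A.~Mondino, G.~Wei, \emph{On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space}, J. Reine Angew. Math. 753 (2019), 211--237.

\bibitem{Mun} O.~Munteanu, \emph{A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds}, J. Differential Geom. 83 (2009), 163--187.

\bibitem{Yau} S.-T.~Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978), 197--203.

\bibitem{ZZ} H.-C.~Zhang, X.-P.~Zhu, \emph{Local Li--Yau's estimates on $\RCD^*(K,N)$ metric measure spaces}, Calc. Var. Partial Differential Equations 55 (2016), Art. 93.

\end{thebibliography}

\end{document}
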